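# Linear stability of Schwarzschild black strings up to the Gregory–Laflamme threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in every dimension that the Gregory–Laflamme mode is the only growing Kaluza–Klein mode of the Schwarzschild black string, and that it exists exactly below a critical wave number $k_n$. On a circle of length less than $2\pi/k_n$, every gravitational perturbation with zero average along the circle stays bounded and decays, up to and including the horizon. The proof writes the canonical energy in terms of connection-level quantities, analogous to those of Hung and Keller.

## 1. Introduction

### Setting

Let $n\ge2$, $f=1-r^{1-n}$, $N=\sqrt f$ and $\kappa=(n-1)/2$. The Schwarzschild–Tangherlini metric of horizon radius $1$ is
$$g=-f\,dt^2+\gamma_0,\qquad \gamma_0=d\rho^2+r^2\mathring g,\qquad d\rho=dr/N .$$
Here $\mathring g$ is the round metric on $S^n$, and $\gamma_0$ is a metric on $M=[0,\infty)_\rho\times S^n$. A prime denotes $\partial_\rho$. Put $dx=dr/f$, $v=t+x$, $V=e^{\kappa(t+x)}$ and $U=-e^{-\kappa(t-x)}$.

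The black string is $\mathbf g=g+dz^2$, with $z\in S^1=\mathbb R/L\mathbb Z$. A solution $\mathbf h$ of the linearized Einstein equations is **admissible** if it is smooth on the closed exterior $\{U\le0\le V\}$ and decays rapidly as $r\to\infty$, with all derivatives, locally uniformly in $t$.

The $z$-average of $\mathbf h$ decouples into linearized gravity, a Maxwell field and a scalar wave on $g$. The problem specific to the string concerns the remainder, so assume that the $z$-average vanishes. Set
$$\xi_z=-\tfrac12\partial_z^{-1}\mathbf h_{zz},\qquad \xi_a=-\partial_z^{-1}(\mathbf h_{az}+\partial_a\xi_z),\qquad H=\mathbf h+\mathcal L_\xi\mathbf g .$$
Then $H(\partial_z,\cdot)=0$. The tensor $H$ is gauge invariant, because
$$\delta R_{azbz}=-\tfrac12\partial_z^2H_{ab}\tag{1}$$
and the background curvature has no $z$-components. The $zz$, $za$ and $ab$ equations say that the coefficient of $e^{ikz}$ in $H$ solves the massive spin-2 (Fierz–Pauli) system on $g$:
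$$\operatorname{tr}H=0,\qquad \operatorname{div}H=0,\qquad \Box H_{ab}+2R_{acbd}H^{cd}=k^2H_{ab}.\tag{2}$$

A **growing mode** is a nonzero solution of (2) with $\mathcal L_{\partial_t}H=\Omega H$ and $\operatorname{Re}\Omega>0$, which is smooth up to the future horizon $\{U=0,V>0\}$ and bounded on $\{t=0,\ r\ge2\}$.

### Results

The number $k_n\in(0,\infty)$ is defined by the variational formula (14).

**Theorem 1.** If $k\ge k_n$, then (2) has no growing mode. If $0<k<k_n$, it has exactly one up to scaling. This mode is spherically symmetric, and its rate $\Omega$ is real. The same classification holds modulo gauge on the black branes $g+dy_1^2+\dots+dy_p^2$, for each wave vector of length $k>0$.

Choose $\tau=t+\tau_1(r)$ with $0\le\partial_x\tau_1\le1$, so that $\tau=v$ for $r\le2$ and $\tau_1$ is constant for $r\ge3$. Measure tensors with the metric $d\tau^2+dr^2+r^2\mathring g+dz^2$.

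**Theorem 2.** Let $\mathbf h$ be admissible with zero $z$-average. Assume:

(S) The spherically symmetric part of $H$ has no Fourier component with $|k|\le k_n$.

Then for every $j\geq 0$, on the whole region $r\ge1$,
$$\sup_{\tau\ge0}\,r^{n/2}|\nabla^jH|<\infty,\qquad \lim_{T\to\infty}\,\sup_{\tau=T}|\nabla^jH|=0 .$$

Condition (S) is automatic if $L<2\pi/k_n$. If $L>2\pi/k_n$, the string is unstable by Theorem 1. The threshold is therefore sharp. We also obtain $k_2\le\sqrt{4/5}\approx0.894$; the numerical value is $0.876$ [KS].

For $n=2$, the $z$-independent fields decay to stationary solutions modulo gauge [DHR, Pa, DR]. Theorem 2 thus completes the proof of linear stability of the five-dimensional black string for $L<2\pi/k_2$. For $n\geq3$, mode stability of $g$ itself is proved in [IK].

We prove no decay rate and no nonlinear statement. Even scalar waves on black strings can decay uniformly at best logarithmically [Be].

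### Previous work

Gregory and Laflamme [GL] found the instability numerically. Hollands and Wald [HW] constructed long-wavelength data with negative canonical energy. Prabhu and Wald [PW] related negative energy to exponential growth and proved that the kinetic energy is positive. Collingbourne [C] constructed growing modes for $n=2$ and $k\in[0.3,0.8]$, with some complementary stability results in spherical symmetry.

On the stability side, Kudoh [Ku] treated the tensor- and vector-type modes analytically. The scalar-type modes with $\ell\ge2$ form a coupled system, and the evidence for their stability has been numerical [Ku, BCP]; see the review [Ko]. Dias and Santos [DS] recently separated (2) on Kerr and computed growth rates numerically.

To my knowledge, mode stability under general perturbations was not proved for any $n$ or $L$, and neither was boundedness or decay. These statements, together with the sharp threshold, are the new results here.

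### Method

Hung and Keller [HK] put the metric in Kaluza–Klein form along a Killing field. They estimate gauge-invariant quantities at the level of the connection, absorb a potential of bad sign using the spectrum of the sphere, and treat the lowest harmonic separately.

Like them, we split along a Killing field, here $\partial_z$, but for perturbations that break that symmetry. Our connection-level quantities are the two second fundamental forms and the normal connection of the leaves $\{t,z=\text{const}\}$. They become gauge invariant once the leaves are required to be extremal. The Schoen–Yau rearrangement [SY] then turns the canonical energy into the sum of squares (7), plus the potential energy of the black hole one dimension lower. No decoupling of the scalar-type system is needed.

## 2. The conserved energy

We construct the canonical energy of [HW] in the form we need. Let $\Sigma=M\times S^1$, $\gamma=\gamma_0+dz^2$ and $B=\partial\Sigma$. Then $R_\gamma=0$ and $\nabla^2N=N\operatorname{Ric}$. On $B$ we have $N=0$ and $N'=\kappa$.

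For a metric $\tilde\gamma$ and a function $\tilde N$ vanishing on $B$, set
$$\mathcal F_{\tilde N}(\tilde\gamma)=-\int_\Sigma\tilde NR_{\tilde\gamma}\,dv_{\tilde\gamma}-2\kappa|B|_{\tilde\gamma}.$$
Integration by parts gives
$$D\mathcal F_{\tilde N}(\bar h)=\int_\Sigma\langle\mathbf P,\bar h\rangle+\int_B(\partial_{\rm in}\tilde N-\kappa)\operatorname{tr}_B\bar h,\tag{3}$$
where $\mathbf P=\tilde N(\operatorname{Ric}-\frac12R\tilde\gamma)-\nabla^2\tilde N+(\Delta\tilde N)\tilde\gamma$ and $\partial_{\rm in}$ is the inward unit normal. So $\gamma$ is a critical point of $\mathcal F_N$. Let $Q$ be the Hessian there, and put $W(h)=\frac12Q(h,h)$.

An admissible $\mathbf h$ induces linearized first and second fundamental forms $(h,K)$ on each slice $t=\text{const}$. With $\mathbf n=N^{-1}\partial_t$, the lapse and shift perturbations are $\nu=-\frac N2\mathbf h(\mathbf n,\mathbf n)$ and $\beta=N\mathbf h(\mathbf n,\cdot)$. Both vanish on $B$. Put $\pi=K-(\operatorname{tr}K)\gamma$. The linearized ADM equations are
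$$\delta R(h)=0,\qquad\operatorname{div}\pi=0,\qquad\dot h=2NK+\mathcal L_\beta\gamma,\qquad\dot\pi=-\delta\mathbf P(h,\nu).$$
Define
$$\mathsf E=W(h)+\int_\Sigma N\langle K,\pi\rangle .$$

**Lemma 3.**

(a) $W$ is invariant under $h\mapsto h+\mathcal L_X\gamma$ for $X$ tangent to $B$. The integral $\int N\langle K,\pi\rangle$ is invariant under $K\mapsto K+\nabla^2\alpha-\alpha\operatorname{Ric}$ for $\alpha|_B=0$. Here $X$ and $\alpha$ decay rapidly.

(b) $\mathsf E$ is independent of $t$.

(c) If $\mathcal L_{\partial_t}\mathbf h=0$, then $\mathsf E=0$.

*Proof.* (a) Diffeomorphism invariance gives $D\mathcal F_N(\mathcal L_X\tilde\gamma)=\int X(N)R_{\tilde\gamma}$ at every $\tilde\gamma$. Linearizing,
$$Q(h,\mathcal L_X\gamma)=\int X(N)\,\delta R(h)=0.\tag{4}$$
This also applies with $\mathcal L_X\gamma$ in place of $h$, so $W$ is invariant.

The tensor $N(\nabla^2\alpha-\alpha\operatorname{Ric})$ is the symmetrized derivative of $N\nabla\alpha-\alpha\nabla N$, which vanishes on $B$. It is therefore orthogonal to divergence-free tensors. Both the old and the new $\pi$ are divergence free, which proves the second invariance.

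(b) Differentiate (3) in the direction $(h,\nu)$. If $\delta R(\bar h)=0$, this gives
$$Q(h,\bar h)=-\int_\Sigma\langle\dot\pi,\bar h\rangle-\frac\kappa2\int_B(\mathbf h_{\mathbf{nn}}+\mathbf h_{\rho\rho})\operatorname{tr}_B\bar h.\tag{5}$$
Take $\bar h=2NK=\dot h-\mathcal L_\beta\gamma$, which vanishes on $B$. By (4) and (5), $Q(h,\dot h)=-2\int N\langle K,\dot\pi\rangle$. This says $\dot{\mathsf E}=0$.

(c) Here $2NK=-\mathcal L_\beta\gamma$, so $\int N\langle K,\pi\rangle=0$. The flow of $\partial_t$ acts by boosts on the normal plane of $B$, so $\mathbf h$ is a multiple of the metric on that plane. Hence $\mathbf h_{\mathbf{nn}}+\mathbf h_{\rho\rho}=0$ on $B$, and (5) gives $W(h)=0$. ∎

Adding $\mathcal L_\xi\mathbf g$, with $\xi$ normal along $B$, changes the linearized mean curvature vector of $B$ by the Jacobi operator $(\Delta_B-n\kappa)\xi$. This operator is invertible. So there is a unique normal field $\xi|_B$ for which $H+\mathcal L_\xi\mathbf g$ has zero linearized mean curvature vector on $B$. Extend $\xi$ with bounded support in $r$, equivariantly under rotations and $z$-translations. Define
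$$E[H]=\mathsf E(H+\mathcal L_\xi\mathbf g).$$

By Lemma 3, the quadratic form $E$ does not depend on the extension and is invariant under time translation. It vanishes on stationary $H$, since boost invariance then forces $\xi|_B=0$.

From now on, $(h,K)$ are the data of $H+\mathcal L_\xi\mathbf g$. In particular, $B$ is minimal in each slice to first order.

## 3. The energy in connection-level variables

In this section $\nabla$, $\Delta$, $\operatorname{tr}$ and $\operatorname{div}$ refer to $M$. We write $O_\infty(r^{-a})$ if the $j$-th derivatives along $M$ are $O(r^{-a-j})$, also after any number of $z$-derivatives.

For a tensor $\hat q=O_\infty(r^{1-n})$ on $M$, let $W_M(\hat q)$ be the $\epsilon^2$-coefficient of
$$-\int_MNR\,dv-2\kappa|\partial M|$$
along $\gamma_0+\epsilon\hat q$. The coefficient is taken under the integral sign, where it is $O(r^{-2n})$ and hence integrable.

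The analogues of (3) and (4) on $M$, with cutoffs and dominated convergence, give two invariances:

- $W_M$ is unchanged by adding a term $\epsilon^2O_\infty(r^{2-2n})$ to the curve of metrics.
- If $\delta R(\hat q)=0$, it is unchanged by adding $\mathcal L_X\gamma_0$ to $\hat q$, for $X=O_\infty(r^{2-n})$ tangent to $\partial M$.

Let $h_M,K_M$ be the restrictions of $h,K$ to $TM$. For each $z$, solve
$$\Delta\alpha=-\operatorname{tr}K_M,\qquad\alpha|_{\partial M}=0,$$
$$\Delta u=\tfrac12\partial_z\operatorname{tr}h_M-\operatorname{div}h_{z\cdot},\qquad u'|_{\partial M}=-h_{z\rho}.$$
These exterior Dirichlet and Neumann problems have unique decaying solutions, and the solutions are $O_\infty(r^{1-n})$. The vector field
$$X=u\,\partial_z-\partial_z^{-1}(h_{z\cdot}+\nabla u)$$
is tangent to $B$. After the gauge change $(\alpha,X)$,
$$h=q+2\phi\,dz^2,\qquad\operatorname{tr}q=0,\qquad\operatorname{tr}K_M=0,\tag{6}$$
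where $q$ is a $z$-dependent tensor on $M$. Set
$$A=\tfrac12\partial_zq,\qquad\zeta=K(\partial_z,\cdot)|_{TM},\qquad\hat q=q+\tfrac2n\phi\gamma_0.$$
Then $\phi,K_{zz}=O_\infty(r^{1-n})$, $\zeta=O_\infty(r^{-n})$ and $q,K_M=O_\infty(r^{-n-1})$.

**Proposition 4.** For each $z$, we have $\delta R(\hat q)=0$, and $\hat q$ preserves minimality of $\partial M$ to first order. Moreover,
$$\boxed{E[H]=\int_\Sigma N\Big(|K_M|^2+2|\zeta|^2+|A|^2+\frac{n+1}n|\nabla\phi|^2\Big)+\int_{S^1}W_M(\hat q)\,dz .}\tag{7}$$

*Proof.* Consider an exact metric $\tilde\gamma=e^{2\phi}dz^2+\gamma_z$. Let $A$ be the second fundamental form of its leaves, and put $\hat\gamma=e^{2\phi/n}\gamma_z$. With operators and norms of $\gamma_z$,
$$R_{\tilde\gamma}=R_{\gamma_z}-2e^{-\phi}\Delta e^\phi-2e^{-\phi}\partial_z\operatorname{tr}A-(\operatorname{tr}A)^2-|A|^2,$$
$$R_{\gamma_z}-2e^{-\phi}\Delta e^\phi=e^{2\phi/n}R_{\hat\gamma}-\tfrac{n+1}n|\nabla\phi|^2 .$$
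Also $|B|_{\tilde\gamma}=\int|\partial M|_{\hat\gamma}\,dz$. The mean curvature of $B$ is $e^{\phi/n}$ times that of $\partial M$ in $\hat\gamma$.

At first order these identities give $\delta R(\hat q)=2\partial_z\operatorname{tr}A$ and the assertion about $\partial M$. At second order, for rapidly decaying $q$ and $\phi$, integration by parts in $z$ gives
$$W(h)=\int W_M(\hat q)\,dz+\int_\Sigma N\Big(\tfrac{n+1}n|\nabla\phi|^2+|A|^2-(\operatorname{tr}A)^2-\tfrac2n\phi\,\partial_z\operatorname{tr}A\Big).$$
Algebraically,
$$\langle K,\pi\rangle=|K_M|^2+2|\zeta|^2-(\operatorname{tr}K_M)^2-2K_{zz}\operatorname{tr}K_M .$$

Apply these formulas with $\alpha$ and $u$ cut off at $r\sim\Lambda$. By Lemma 3(a), the energy is unchanged. All integrands are $O(r^{-2n})$ uniformly in $\Lambda$. Let $\Lambda\to\infty$ and use (6). ∎

## 4. Positivity away from spherical symmetry

The next statement is the linearized Riemannian Penrose inequality. We prove it directly in all dimensions, in the spirit of Moncrief's reduction [Mo] and the $S$-deformation of [IK].

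**Proposition 5.** Let $\hat q=O_\infty(r^{1-n})$ satisfy $\delta R(\hat q)=0$ and preserve minimality of $\partial M$ to first order. If its $O(n+1)$-average vanishes, then $W_M(\hat q)\ge0$.

*Proof.* Write a metric on $M$ using a radial lapse $e^a$, a shift $b$, and metrics $\varsigma$ on the spheres $S_\rho$. Let $\vartheta$ be their mean curvature and $\mathring{\mathrm{II}}$ their trace-free second fundamental form. Then
$$R=R_\varsigma-2e^{-a}(\partial_\rho-b)\vartheta-\tfrac{n+1}n\vartheta^2-|\mathring{\mathrm{II}}|^2-2e^{-a}\Delta_\varsigma e^a.\tag{8}$$
Put
$$\vartheta_0=\frac{nN}r,\qquad\eta=\vartheta-\vartheta_0,\qquad R_0=\frac{n(n-1)}{r^2},\qquad\varpi=2N'+\frac{2(n-1)}nN\vartheta_0 .$$
Using $\frac d{d\rho}\int_{S_\rho}F=\int_{S_\rho}\big((\partial_\rho-b)F+e^a\vartheta F\big)$ and $2N'=(n-1)r^{-n}$, we obtain
$$\begin{aligned}-\int_{S_\rho}NRe^a={}&\frac d{d\rho}\int_{S_\rho}(2N\vartheta-\varpi)+\int_{S_\rho}Ne^a\Big(|\mathring{\mathrm{II}}|^2-\tfrac{n-1}n\eta^2\Big)\\&+\int_{S_\rho}(e^a-1)\big(2N'\eta-N(R_\varsigma-R_0)\big)-N\int_{S_\rho}\Big(R_\varsigma-\tfrac{n-2}nR_0\Big).\end{aligned}\tag{9}$$
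Integrate in $\rho$. The total derivative cancels $-2\kappa|\partial M|$, and its second-order part at infinity is $O(r^{1-n})$. The last integral in (9) is an Einstein–Hilbert functional for which the round metric is critical.

The form $W_M$ is $O(n+1)$-invariant. So we may treat tensor, vector and scalar harmonics one at a time.

*Tensor type.* Here $a=\eta=0$ to first order, and $\delta\varsigma=r^2T$ with $T$ transverse and trace free. The last term of (9) contributes $\frac14Nr^{n-2}\int(|\mathring\nabla T|^2+2|T|^2)$. The only other contribution is $N|\mathring{\mathrm{II}}|^2$. Both are nonnegative.

*Vector type.* A diffeomorphism tangent to the spheres makes $\delta\varsigma=0$. Again $a=\eta=0$, and only $N|\mathring{\mathrm{II}}|^2$ remains.

*Scalar type.* Let $Y$ be a normalized spherical harmonic of degree $\ell\ge1$. Put
$$\lambda=\ell(\ell+n-1),\qquad\mu=\lambda-n,\qquad y=r^{n-1},\qquad\Theta=\mu y+\tfrac12n(n+1).$$
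After a diffeomorphism tangent to the spheres, $\delta\varsigma=2\sigma Yr^2\mathring g$. Write the other first-order quantities as $aY$, $b\,dY$ and $\eta Y$, with radial coefficients. The definition of $\vartheta$ and the linearization of (8) give
$$\eta=n\sigma'+\frac{\lambda b}{r^2}-\vartheta_0a,\qquad(r^{n+1}\eta)'=(n-1)\mu y\sigma+\Theta a.\tag{10}$$

We have $\delta R_\varsigma=2(n-1)\mu\sigma Y/r^2$. The trace-free Hessian of $Y$ has squared $L^2$ norm $\frac{n-1}n\lambda\mu$. The last integral in (9) has second-order part $(n-1)(n-2)\mu r^{n-2}\sigma^2$. Hence
$$\frac{W_M}{n-1}=\int_0^\infty\Big\{a\eta+Nr^{n-2}\Big[\frac{\lambda\mu b^2}{nr^2}-\frac{r^2\eta^2}n-2\mu a\sigma-(n-2)\mu\sigma^2\Big]\Big\}d\rho.\tag{11}$$

If $\ell=1$, then $\mu=0$. By (10) the integrand equals $(r^{n+1}\eta^2)'/(n(n+1))$. Since $\eta(0)=0$ and $\eta=O(r^{-n})$, we get $W_M=0$.

Let $\ell\ge2$. The vector field $\xi Y\partial_\rho$ changes $\eta$ by $(\lambda r^{-2}+\vartheta_0')\xi=r^{-n-1}\Theta\xi$. The choice $\xi=-r^{n+1}\eta/\Theta$ vanishes at $\rho=0$ and is $O_\infty(r^{2-n})$. So we may assume $\eta=0$. With $D\sigma=\sigma_y+\mu\sigma/\Theta$, equations (10) become
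$$a=-\frac{(n-1)\mu y}\Theta\sigma,\qquad\frac{\lambda b}r=-n(n-1)Ny\,D\sigma .$$
Substituting in (11) gives $W_M=\mu\int_1^\infty\mathcal I\,dy$, where
$$\mathcal I=\frac{n(n-1)^2}\lambda y(y-1)(D\sigma)^2+\Big(\frac{2(n-1)\mu y}\Theta-(n-2)\Big)\sigma^2 .$$
Using $\mu=(\ell-1)(\ell+n)$, one checks by expansion that
$$\begin{aligned}\mathcal I+\frac{n(n-1)}{\ell+n-1}\partial_y\big((y-1)\sigma^2\big)={}&\frac{n(n-1)^2}\lambda y(y-1)\Big(D\sigma+\frac{\ell\sigma}{(n-1)y}\Big)^2\\&+\frac n{\ell+n-1}\Big(\frac\ell y+\frac{(n-1)(\ell-1)(2\ell+n-1)}\Theta\Big)\sigma^2 .\end{aligned}$$
The right side is nonnegative. The total derivative integrates to zero because $\sigma=O(1/y)$. ∎

## 5. The lowest harmonic and coercivity

Suppose that $q$ and $\phi$ are spherically symmetric. Write $q=2e\,(n\,d\rho^2-r^2\mathring g)$ for a function $e$. Then
$$\hat q=2a\,d\rho^2+2\sigma r^2\mathring g,\qquad a=\phi/n+ne,\qquad\sigma=\phi/n-e .$$
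Minimality of $\partial M$ means $\sigma'(0)=0$.

For a metric $ds^2+\mathsf r^2\mathring g$, the Misner–Sharp mass $\mathfrak m=\mathsf r^{n-1}(1-\mathsf r_s^2)$ satisfies $n\,d\mathfrak m=\mathsf r_sR\,\mathsf r^nds$. Along our perturbation $R=O(\epsilon^2)$ and $\mathsf r_s=N+O(\epsilon)$. This has two consequences.

First, $NR\,\mathsf r^nds=n\,d\mathfrak m$ to second order. The second-order part of $\mathfrak m$ vanishes at infinity, and $\mathfrak m=\mathsf r^{n-1}$ on $\partial M$. So $W_M/|S^n|$ is the second-order part of $n\mathsf r^{n-1}-(n-1)\mathsf r^n$ at $\rho=0$. This equals $-\frac12n(n-1)\sigma(0)^2$.

Second, $\delta\mathfrak m$ is constant:
$$(n-1)\sigma+2r^{n-1}f(a-\sigma-r\sigma_r)=(n-1)\sigma(0).$$
Put $Z=(\sigma-\sigma(0))/N$ and $\chi=\phi/n-\sigma(0)$. Then this equation reads
$$e=\frac{rZ'}{n+1},\qquad\chi=NZ+e.\tag{12}$$

Let $\mathcal Z$ be the space of smooth functions $Z$ of $\rho\in[0,\infty)$ with $Z(0)=0$ and $Z'=O_\infty(r^{-n-2})$. For $Z\in\mathcal Z$, define $e$ and $\chi$ by (12), and set
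$$I_0=\frac{n-1}{2(n+1)}Z(\infty)^2,\qquad I_1=\int_1^\infty r^nf\chi_r^2\,dr,\qquad I_2=\int_1^\infty r^ne^2\,dr .$$
At wave number $k$, the terms of (7) containing $\phi$, $A$ and $W_M$ equal, up to a common positive factor,
$$I_1+k^2I_2-I_0.\tag{13}$$
We therefore define
$$k_n^2=\sup_{0\ne Z\in\mathcal Z}\frac{I_0-I_1}{I_2}.\tag{14}$$

**Lemma 6.** The supremum (14) is positive and finite. If $k_*>k_n$, there is $c>0$ such that (13) is at least $c(I_1+k^2I_2)$ for all $|k|\ge k_*$.

*Proof.* The function $Z=(n+1)r^{-n-1}\int_0^\rho r^nd\rho$ has $\chi\equiv1$ and equals $1+O_\infty(r^{1-n})$. Cut off $Z-1$ at $r\sim\Lambda$. The result lies in $\mathcal Z$, with $Z(\infty)=1$ and $I_1=O(\Lambda^{1-n})$. So the supremum is positive.

For any $Z\in\mathcal Z$, we have $(N^3Z)_r=\frac32f_r(\chi-e)+(n+1)fe/r$. Integrating this, and then integrating by parts, gives
$$Z(\infty)=\int_1^\infty\Big[3f\chi_r+\Big(3f_r-\frac{2(n+1)f}r\Big)e\Big]dr .$$
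Since $\int_1^\infty fr^{-n}dr=1/(2(n-1))$, Cauchy–Schwarz gives, for every $\Lambda>0$,
$$I_0\le\Big(\frac9{4(n+1)}+\frac{C_n}\Lambda\Big)(I_1+\Lambda I_2),$$
where
$$C_n=\frac{n-1}{2(n+1)}\int_1^\infty\Big(3f_r-\frac{2(n+1)f}r\Big)^2\frac{dr}{r^n}.$$
Taking $\Lambda=8C_n$ yields $I_0\le\frac78I_1+7C_nI_2$, so $k_n<\infty$. Take a convex combination of this inequality, with small weight, and $I_0\le I_1+k_n^2I_2$. This proves the last assertion. ∎

For $n=2$ one finds $C_2=1/5$, and $\Lambda=4/5$ gives $k_2^2\le4/5$.

**Proposition 7.** Assume (S). For every $r_1>1$ and every $t$,
$$\|H(t)\|^2_{H^{-1}(\Sigma\cap\{r>r_1\})}\le C(n,L,r_1)\,E[H].$$

*Proof.* All our gauge changes commute with rotations and $z$-translations. The wave numbers are discrete. Propositions 4 and 5 and Lemma 6 therefore give
$$E[H]\ge c\int_\Sigma N\big(|K_M|^2+|\partial_zq|^2+|\nabla\phi|^2\big).$$
Evaluate the invariant (1) in the gauge (6). The Gauss equation gives
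$$H_{ij}=q_{ij}+2\nabla_i\nabla_j\partial_z^{-2}\phi .$$
The Codazzi equation and the momentum constraint give
$$\tfrac12\partial_z^2H_{\mathbf ni}=\pm(\nabla_iK_{zz}-\partial_z\zeta_i)=\pm(\operatorname{div}K_M)_i .$$
Finally $H_{\mathbf{nn}}=\gamma_0^{ij}H_{ij}$. Since $\partial_z^{-1}$ is bounded on $L^2$, the estimate follows. ∎

## 6. Boundedness

Assume (S). The tensor $H$ solves $PH=0$, where $(PH)_{ab}=\Box_{\mathbf g}H_{ab}+2R_{acbd}H^{cd}$. Proposition 7 applies to all Lie derivatives of $H$ along $\partial_t$, $\partial_z$ and rotations.

On $r>r_1$, move the time derivatives in $PH=0$ to the right side. What remains is a uniformly elliptic system on $\Sigma$. Iterated interior estimates bound all Sobolev norms of $H$ and its Killing derivatives on each region $r\ge r_2>1$, uniformly for $t\in\mathbb R$. The radial trace inequality and Sobolev embedding on $S^n\times S^1$ then give
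$$|\nabla^jH|\le C_{j,r_2}\,r^{-n/2}\qquad(r\ge r_2,\ t\in\mathbb R).\tag{15}$$

To reach the horizon we use the red-shift commutation of Dafermos and Rodnianski [DR]. In the coordinates $(v,r)$, a tensor is a function with values in sections of a fixed bundle over $B$. We have
$$P=2\partial_v\partial_r+f\partial_r^2+\Delta_r+P_1,\qquad\Delta_r=r^{-2}\Delta_{S^n}+\partial_z^2,$$
where $P_1$ is of first order with smooth, $v$-independent coefficients. Write $u_i=\partial_r^iu$, and let $\|\cdot\|$ be the norm of $L^2([1,r_1]\times B)$ at fixed $v$.

**Lemma 8.** For each large $j$ there are $r_1>1$, constants $c,C>0$, and a translation-invariant quadratic energy $\mathsf e(v)\simeq\|\partial_ru_j\|^2+\|\nabla_Bu_j\|^2$ with the following property. Every smooth $u$ satisfies
$$\frac{d\mathsf e}{dv}+c\,\mathsf e\le C\mathcal R,\qquad\mathcal R=\sum_{i\le j}\|\partial_r^iPu\|^2+\sum_{i\le j+1}\int_B|\nabla^iu|^2\Big|_{r=r_1}.$$

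*Proof.* Let $r_1=1+\delta\le2$, and let $a_1$ be the coefficient of $\partial_r$ in $P_1$. Commuting gives
$$\big(2\partial_v\partial_r+f\partial_r^2+\Delta_r+(jf_r+a_1)\partial_r\big)u_j=F .$$
The source $F$ consists of $\partial_r^jPu$, of $u_i,\partial_vu_i,\nabla_Bu_i$ with $i\le j$, and of $\Delta_{S^n}u_i$ with $i<j$. The last terms are controlled in $L^2(B)$ by $\Delta_ru_i$, which we eliminate inductively using the $i$-times commuted equation. Integrating the lower-order terms inward from $r_1$ gives
$$\|F\|\le C_j\big(\|\partial_vu_j\|+\|\nabla_Bu_j\|+\delta\|\partial_ru_j\|+\mathcal R^{1/2}\big).$$

Multiply the equation by $\theta(\partial_ru_j-\partial_vu_j)$, where $\theta=1+\Lambda(r-1)$ and $\Lambda\delta\le1$. Integrate over $[1,r_1]\times B$. This produces the $v$-derivative of
$$\mathsf e=\int\theta\Big(\big(1+\tfrac f2\big)|\partial_ru_j|^2-\tfrac12\langle\Delta_ru_j,u_j\rangle\Big).$$
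The boundary term at $r=1$ is $\int_B(|\partial_vu_j|^2+\frac12|\nabla_Bu_j|^2)\ge0$. The one at $r_1$ is $O(\mathcal R)$. The bulk term is at least
$$\Big(\frac jC-C\Big)\|\partial_ru_j\|^2+\Big(\frac\Lambda C-C\Big)\big(\|\partial_vu_j\|^2+\|\nabla_Bu_j\|^2\big)-Cj\|\partial_ru_j\|\|\partial_vu_j\|,$$
with $C$ independent of $j,\Lambda,\delta$. Choose $j$ large, then $\Lambda$ large, then $\delta$ small. The bulk term is then coercive and absorbs the contribution of $F$, up to $C\mathcal R$. ∎

Apply the lemma to $H$ and its Killing derivatives. By (15), $\mathcal R$ is bounded, so $\mathsf e$ is bounded for $v\ge0$. Integration from $r_1$ and Sobolev embedding bound every derivative of $H$ up to the future horizon. This proves the first assertion of Theorem 2. Time reflection gives the corresponding bound up to the past horizon.

## 7. Decay

Call an isotypic component for $O(n+1)\times S^1$ a *sector*. The bounds just proved make the expansion into sectors converge uniformly. They also give equicontinuity and uniform smallness at large $r$. So it suffices to show that, in one complexified sector, $H(t,r_0)\to0$ for each $r_0>1$.

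In a sector, the equation $Pu=0$ at a fixed frequency $e^{-i\omega t}$ is a finite system of ODEs in $r$. We need two facts about it.

**(A) Infinity.** The system has the form $u_{rr}=(k^2-\omega^2)u+O(1/r)(u,u_r)$. If $k^2-\omega^2\notin(-\infty,0]$, it has an exponential dichotomy. Bounded solutions then decay exponentially with all derivatives.

**(B) The horizons.** Suppose $\omega$ is real and $u$ is smooth up to both $\{U=0,V>0\}$ and $\{V=0,U<0\}$. Since $\partial_t=\kappa(V\partial_V-U\partial_U)$, each Kruskal component of $u$ has the two forms
$$V^{-m-i\omega/\kappa}F_+(UV)=|U|^{m+i\omega/\kappa}F_-(UV).$$
Here $m\in\mathbb Z$, and $F_\pm$ are smooth up to $0$.

If $\omega=0$, one of these two expressions is smooth at $U=V=0$. So $u$ is smooth on the closed exterior.

If $\omega\ne0$, the relation $F_+(s)=|s|^{m+i\omega/\kappa}F_-(s)$ forces $F_\pm$ to vanish to infinite order at $0$. In ingoing coordinates the ODE gives $(r-1)|\partial_r(u,u_r)|\le C|(u,u_r)|$. Gronwall's inequality then yields $u=0$.

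### The spectral measure

Let $\mathbf y(t)=(H,\partial_rH)(t,r_0)$, a vector in a finite-dimensional space. Section 6 shows that
$$|\mathbf y(0)|^2\le C\sum_{i\le i_0}E[\partial_t^iH]$$
for some $i_0$. The sum is a squared Hilbert norm on the admissible solutions in the sector. Time translation extends to a strongly continuous unitary group on the completion. By the spectral theorem,
$$\mathbf y(t)=\int e^{-i\omega t}\,\mathbf e(\omega)\,d\mathsf m(\omega),$$
where $\mathsf m$ is a finite positive measure and $|\mathbf e|=1$.

We claim that the singular part of $\mathsf m$ is concentrated at $\omega=0$. Write $\mathcal C[\mathsf m](w)=\int(\omega-w)^{-1}d\mathsf m(\omega)$. We use Poltoratski's theorem [Po, JL] together with the classical theorem of de la Vallée Poussin. They state that, for almost every $\omega_0$ with respect to the singular part,
$$\frac{\mathcal C[\mathbf e\mathsf m](\omega_0\pm i\epsilon)}{\mathcal C[\mathsf m](\omega_0\pm i\epsilon)}\to\mathbf e(\omega_0),\qquad|\mathcal C[\mathsf m](\omega_0\pm i\epsilon)|\to\infty\qquad(\epsilon\downarrow0).\tag{16}$$

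Suppose (16) holds at some $\omega_0\ne0$. Let $\theta(v)$ be smooth, equal to $0$ for $v\le0$ and to $1$ for $v\ge1$. With $\omega_\epsilon=\omega_0+i\epsilon$, set
$$u^\epsilon(t)=\frac i{\mathcal C[\mathsf m](\omega_\epsilon)}\int_{\mathbb R}e^{i\omega_\epsilon s}(\theta H)(t+s)\,ds .$$
This tensor has frequency $\omega_\epsilon$. By Section 6 it is smooth up to the future horizon.

Since $P(\theta H)$ is supported in $0\le v\le1$, the second limit in (16) gives $Pu^\epsilon\to0$ smoothly on compact sets, up to that horizon. The first limit shows that the radial Cauchy data of $u^\epsilon$ at $(0,r_0)$ tend to $\mathbf e(\omega_0)$. So on $r>1$, $u^\epsilon$ converges to the solution $u$ of $Pu=0$ with frequency $\omega_0$ and these data.

Apply Lemma 8 to $u^\epsilon$. Here $d\mathsf e/dv=2\epsilon\,\mathsf e\ge0$, so $\mathsf e\le C\mathcal R$ is bounded as $\epsilon\to0$. This holds for every large $j$. Hence $u$ is smooth up to the future horizon.

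The time-reversed argument uses the lower sign in (16) and produces the same Cauchy data. So the same $u$ is smooth up to the past horizon. By (B), $u=0$, which contradicts $|\mathbf e(\omega_0)|=1$. This proves the claim.

### The stationary limit

By the claim and the Riemann–Lebesgue lemma, $H(t,r_0)$ has a common limit $H_0(r_0)$ as $t\to\pm\infty$, for each $r_0>1$. By Section 6, $H_0$ is a stationary solution of (2), bounded at infinity and smooth up to both horizons. By (A) and (B), it is admissible.

Lemma 3(c) gives $E[H_0]=0$, and Proposition 7 then gives $H_0=0$. This proves Theorem 2. ∎

## 8. Growing modes

Take $L=2\pi/k$. By (A), the projection of a growing mode to any sector decays exponentially at infinity.

### 8.1. Non-spherical sectors

Let $H$ be a growing mode in a non-spherical sector. It need not be smooth at $V=0$, so we first replace it by an admissible solution.

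For small $c_0>0$, the hypersurface $\{U+V=c_0\}$ is a Cauchy surface of the Kruskal spacetime. Extend the Cauchy data of $H$ smoothly from $U\le0$ to this whole surface, within the sector. Solve the wave equation in (2) with these data, and call the solution $u$. By domain of dependence, $u=H$ on $\{U\le0,\ V\ge c_0\}$.

Now apply the standard spin-2 projector:
$$\tilde u=u-2k^{-2}\operatorname{sym}\nabla\operatorname{div}u+k^{-4}\nabla^2\operatorname{div}\operatorname{div}u,$$
$$\tilde H=\tilde u-\frac1{n+1}(g-k^{-2}\nabla^2)\operatorname{tr}\tilde u .$$
On a Ricci-flat background these operations commute with the wave operators. Hence $\tilde H$ solves all of (2). It is smooth, and it equals $H$ on $\{U\le0,\ V\ge c_0\}$. So $e^{ikz}\tilde H$ is admissible, satisfies (S), and grows exponentially. This contradicts Theorem 2.

### 8.2. The spherical master equation

Spherical master equations are known [HM, BCP, C]. We derive the version that matches (13).

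Let $H$ be spherically symmetric and trace free, with angular part $2\sigma r^2\mathring g$. Put $\mathcal E=\delta G(H)+\frac{k^2}2H$, where $G$ is the Einstein tensor. Then (2) is equivalent to $\mathcal E=0$ and $\operatorname{div}H=0$.

For a metric $g^{(2)}+\mathsf r^2\mathring g$, let $\mathfrak m=\mathsf r^{n-1}(1-|\nabla\mathsf r|^2)$. With indices on the two-dimensional factor,
$$\nabla_a\mathfrak m=\tfrac2n\mathsf r^n(G_{ab}-g_{ab}G^c_c)\nabla^b\mathsf r,\qquad G^r_r=\frac n{\mathsf r}\big(\nabla_t\nabla^t\mathsf r-\kappa\,\mathfrak m\,\mathsf r^{-n}\big).\tag{17}$$
Define
$$s=r^{n+1}\sigma,\qquad p=\frac{n\,\delta\mathfrak m}{k^2},\qquad\Psi=p+2s,$$
$$b=\frac{2k^2}nr^{n+1},\qquad J=n-1+b,\qquad w=\frac{r^n}{J^2}.$$

By (17) and the trace condition, $\mathcal E^t_t=\mathcal E^r_t=0$ is equivalent to
$$H^t_t=r^{-n}p_r,\qquad H^r_t=-r^{-n}p_t,\qquad H^r_r=-2n\sigma-r^{-n}p_r.\tag{18}$$
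Given (18), the formula $\delta\mathfrak m=(n-1)\sigma+r^{n-1}f\big(H^r_r-2(r\sigma)_r\big)$ turns the definition of $p$ into
$$Js=r^nf\Psi_r+\tfrac12b\Psi.\tag{19}$$
So $\Psi$ determines $H$. Conversely, any $\Psi$ defines through (18) and (19) a trace-free $H$ with $\mathcal E^t_t=\mathcal E^r_t=0$.

For such $H$ we have $(\operatorname{div}H)_t=0$, and $d=(\operatorname{div}H)_r$ satisfies
$$r^nf^2d=p_{tt}-p_{xx}-\frac{2nf}r\Big(s_x+\frac{f_r}2s\Big).\tag{20}$$
Also
$$\delta(\nabla_t\nabla^t\mathsf r)=-\frac{(s+p)_{tt}}{fr^n}+\frac f2\partial_rH^t_t+\frac{f_r}2\big((r\sigma)_r-H^r_r\big).$$
Insert this in (17), eliminate $p_{rr}$ by (20), and use (19) and its $r$-derivative. The result is
$$\begin{aligned}\tfrac2nr^{n+1}\mathcal E^r_r+r^nfd&=-\frac{\Psi_{tt}}f+(f\Psi_r)_r+n(n-1)\sigma-2k^2s+\frac{2k^2}np\\&=-\frac{\Psi_{tt}}f+\frac{(wf\Psi_r)_r}w-k^2\Big(1-\frac{2(n^2-1)}{nJ}\Big)\Psi=:\mathcal M\Psi .\end{aligned}$$
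Thus (2) implies $\mathcal M\Psi=0$.

Conversely, suppose $\mathcal M\Psi=0$. Then $\mathcal E^r_r=-nfd/(2r)$, while
$$\operatorname{tr}\mathcal E=-\tfrac n2\operatorname{div}\operatorname{div}H=-\tfrac n2r^{-n}(r^nfd)_r .$$
The $r$-component of the Bianchi identity $\operatorname{div}\mathcal E=\frac{k^2}2\operatorname{div}H$ reduces to $-\frac{nf_r}{4r}d=\frac{k^2}2d$. So $d=0$, hence $\mathcal E=0$, and (2) holds.

In the variable $\sqrt w\,\Psi$, the master equation reads $(\partial_t^2+\mathcal A_k)(\sqrt w\,\Psi)=0$, with $\mathcal A_k=-\partial_x^2+\mathcal V$. The potential is $O(f)$ as $x\to-\infty$ and tends to $k^2$ as $x\to+\infty$. So $\mathcal A_k$ is self-adjoint with essential spectrum $[0,\infty)$.

For a growing mode, $\Psi$ is $e^{\Omega v}$ times a function of $r$ that is smooth at $r=1$. It therefore gives an $L^2$ eigenfunction of $\mathcal A_k$ with eigenvalue $-\Omega^2$. In particular $\Omega$ is real.

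Conversely, take an eigenfunction with eigenvalue $-\Omega^2$, where $\Omega>0$. It decays exponentially at infinity. By Frobenius theory, $\Psi$, $s$ and $p$ are $e^{\Omega v}$ times functions smooth at $r=1$. In $(v,r)$ coordinates, (18) shows that $H_{vv}$, $H_{vr}$ and
$$fH_{rr}=-2r^{-n}(\partial_rp+ns/r)$$
are smooth. Equation (20) with $d=0$, divided by $f$ and evaluated at $r=1$, gives $(2\Omega+f_r)(\partial_rp+ns)=0$. So $H_{rr}$ is smooth too.

Spherical growing modes therefore correspond exactly to eigenfunctions of $\mathcal A_k$ with negative eigenvalue.

### 8.3. Counting negative eigenvalues

The quadratic form of $\mathcal A_k$, evaluated on $\sqrt w\,\psi$, is
$$\mathcal Q(\psi)=\int_1^\infty\Big\{w\big(f\psi_r^2-f_r\psi\psi_r+k^2\psi^2\big)+\kappa\,\partial_r\big(\psi^2/J^2\big)\Big\}dr .$$
For $Z\in\mathcal Z$, put
$$\psi=(n-1)NZ+Je=J\chi-bNZ.\tag{21}$$
By (12), $\psi_r=J\chi_r-bf_rZ/(2N)$. Substitute this and use $wf_r=(n-1)/J^2$ and $wk^2=nb/(2rJ^2)$. We find
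$$w\big(f\psi_r^2-f_r\psi\psi_r+k^2\psi^2\big)=r^n(f\chi_r^2+k^2e^2)+\kappa\,\partial_r\Big[\frac bJ\Big(\frac n{n+1}-\frac{r^{1-n}}2\Big)Z^2-\chi^2\Big].$$
At $r=1$ we have $Z=0$ and $\psi/J=\chi$. At infinity, $\psi/J\to0$ and $\chi\to Z(\infty)$. Hence
$$\mathcal Q(\psi)=I_1+k^2I_2-I_0.\tag{22}$$

Every $\psi\in C_c^\infty(1,\infty)$ arises from a unique $Z\in\mathcal Z$. Indeed, (21) is a regular linear ODE for $Z$, and at large $r$ it reads $Z'=O_\infty(r^{-n-2})Z$.

By (22) and (14), $\mathcal A_k\ge0$ for $k\ge k_n$. For every $k$, the form $\mathcal Q$ is nonnegative on the subspace $Z(\infty)=0$, which has codimension at most one. So $\mathcal A_k$ has at most one negative eigenvalue, counted with multiplicity.

If $k<k_n$, some $Z\in\mathcal Z$ makes (22) negative. The corresponding $\psi$ is bounded and has $\psi_x=O(N)$ at the horizon, while $w=O(r^{-n-2})$ at infinity. Cutting $\psi$ off over $\Lambda\le|x|\le2\Lambda$ therefore changes $\mathcal Q$ by $o(1)$ as $\Lambda\to\infty$. So a negative eigenvalue exists. This proves Theorem 1 for the system (2).

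### 8.4. Branes

Choose $z$ along the wave vector, and let $I,I'$ label the other flat directions. Impose $H(\partial_z,\cdot)=0$ as in Section 1. Then $H_{II'}$ are Klein–Gordon fields and $H_{aI}$ are Proca fields on $g$, all of mass $k$.

Both kinds of field satisfy the dominant energy condition. So in each sector their $\partial_t$-energy on $\{\tau=\text{const}\}$ is finite, nonnegative and nonincreasing. For a growing mode it is also proportional to $e^{2\tau\operatorname{Re}\Omega}$, so it vanishes. These fields therefore vanish for $r\ge3$, and then everywhere by ODE uniqueness. The remaining components solve (2). This completes the proof of Theorem 1. ∎

## References

- [BCP] R. Brito, V. Cardoso, P. Pani, *Massive spin-2 fields on black hole spacetimes*, arXiv:1304.6725.
- [Be] G. Benomio, *The stable trapping phenomenon for black strings and black rings and its obstructions on the decay of linear waves*, arXiv:1809.07795.
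- [C] S. Collingbourne, *The Gregory–Laflamme instability of the Schwarzschild black string exterior*, J. Math. Phys. 62 (2021); arXiv:2007.08441.
- [DHR] M. Dafermos, G. Holzegel, I. Rodnianski, *The linear stability of the Schwarzschild solution to gravitational perturbations*, Acta Math. 222 (2019).
- [DR] M. Dafermos, I. Rodnianski, *Lectures on black holes and linear waves*, arXiv:0811.0354.
- [DS] Ó. Dias, J. Santos, *Separation of variables for massive spin-2 fields on the Kerr black hole*, arXiv:2610.40780.
- [GL] R. Gregory, R. Laflamme, *Black strings and p-branes are unstable*, Phys. Rev. Lett. 70 (1993).
- [HK] P.-K. Hung, J. Keller, *Linear stability of Schwarzschild spacetime subject to axial perturbations*, arXiv preprint (2016).
- [HM] J. Hovdebo, R. Myers, *Black rings, boosted strings and Gregory–Laflamme*, Phys. Rev. D 73 (2006).
- [HW] S. Hollands, R. Wald, *Stability of black holes and black branes*, Comm. Math. Phys. 321 (2013).
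- [IK] A. Ishibashi, H. Kodama, *Stability of higher-dimensional Schwarzschild black holes*, Prog. Theor. Phys. 110 (2003).
- [JL] V. Jakšić, Y. Last, *A new proof of Poltoratskii's theorem*, J. Funct. Anal. 215 (2004).
- [Ko] H. Kodama, *Perturbations and stability of higher-dimensional black holes*, arXiv:0712.2703.
- [KS] B. Kol, E. Sorkin, *On black-brane instability in an arbitrary dimension*, arXiv:gr-qc/0407058.
- [Ku] H. Kudoh, *Origin of black string instability*, arXiv:hep-th/0602001.
- [Mo] V. Moncrief, *Gravitational perturbations of spherically symmetric systems. I*, Ann. Physics 88 (1974).
- [Pa] F. Pasqualotto, *The spin ±1 Teukolsky equations and the Maxwell system on Schwarzschild*, Ann. Henri Poincaré 20 (2019).
- [Po] A. Poltoratski, *Boundary behavior of pseudocontinuable functions*, St. Petersburg Math. J. 5 (1994).
- [PW] K. Prabhu, R. Wald, *Black hole instabilities and exponential growth*, arXiv:1501.02522.
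- [SY] R. Schoen, S.-T. Yau, *On the structure of manifolds with positive scalar curvature*, Manuscripta Math. 28 (1979).
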